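\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbf H}
\newcommand{\II}{\mathbf I}
\newcommand{\MM}{\mathsf M}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\epsilon}

\title{Inhomogeneous Strichartz estimates using brooms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
In every dimension $n\ge3$ we determine, up to boundary cases, the spatial
exponents for which the Schr\"odinger equation satisfies an inhomogeneous
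Strichartz estimate. The main case is $n=3$. There we apply a broom argument at
every scale and combine it with the planar Furstenberg estimate and a sumset
inequality for the set of scales.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We close the gap between the sufficient and the necessary conditions of Foschi
\cite{Fo} and Vilela \cite{Vi} in Problem~\ref{prob} below.

\begin{definition}
Let $n\ge3$ and $U(t)=e^{it\Delta/2}$ on $\R^n$. The pair $(r,\tilde r)$ is
\emph{attainable} if, for some $q,\tilde q\in[1,\infty]$,
\begin{equation}\label{str}
\Big\|\int_{-\infty}^tU(t-s)F(s)\,ds\Big\|_{L^q_tL^r_x}
\lesssim\|F\|_{L^{\tilde q'}_tL^{\tilde r'}_x}.
\end{equation}
\end{definition}

Scaling and translation invariance force
\begin{equation}\label{scal}
\frac1q+\frac1{\tilde q}=\sigma(r,\tilde r)
:=\frac n2\Big(1-\frac1r-\frac1{\tilde r}\Big)\le1 .
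\end{equation}
By duality we may suppose that $r\le\tilde r$.

\begin{problem}[\cite{Fo,Vi}; see also \cite{KS,BCL}]\label{prob}
Which pairs are attainable?
\end{problem}

In 1994, Kato \cite{Ka} proved \eqref{str} for a range of exponents for which the
homogeneous estimates are unavailable. In 1998, Keel and Tao \cite{KT} proved the
endpoint homogeneous estimate. Foschi (2005) and Vilela (2007) developed their
method. To describe the outcome, let $2<r\le\tilde r<\infty$ and
$\sigma(r,\tilde r)<1$, and consider the condition
\begin{equation}\label{cond}
n\Big(\frac1r-\frac1{\tilde r}\Big)<1-c\Big(\frac12-\frac1r\Big).
\end{equation}
They showed that it is sufficient with $c=2$, and that its non-strict form is
necessary with $c=0$. In 2016, Koh and Seo \cite{KS} obtained the corner points of
the sufficient range, as well as further necessary conditions for \eqref{str}.
We show that the correct value is $c=1/2$.

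\begin{theorem}\label{main}
Let $n\ge3$, $2<r\le\tilde r<\infty$ and $\sigma(r,\tilde r)<1$. The pair
$(r,\tilde r)$ is attainable if
\[\frac{2n-1}r-\frac{2n}{\tilde r}<\frac32,\]
and it is not attainable if the left side exceeds $\frac32$.
\end{theorem}

In $\R^3$, the corner of the region is $(\frac1r,\frac1{\tilde r})=(\frac7{22},\frac1{66})$.
The corners given by $c=2$ and $c=0$ are $(\frac14,\frac1{12})$ and $(\frac13,0)$.
We do not decide the boundary cases, and we do not list all the time exponents
that go with a given pair.

The positive part comes from an estimate for thin sources. Throughout,
\[\kappa=n-\tfrac54,\qquad p=2+\tfrac2\kappa .\]

\begin{theorem}\label{thin}
Let $0<\delta\le\frac12$ and $S\subset[0,1]$. Suppose that $|F|\le1$, that $F$ is
supported in $S\times\R^n$, and that each $F(s)$ vanishes off a set of measure
$\delta^n$. Then $u(t)=\int U(t-s)F(s)\,ds$ satisfies
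\[\int_2^3\!\!\int|u|^p\lesssim_\eps\delta^{-\eps}\,\delta^{n+2}|S|\;\delta^{(2n+3/2)/\kappa}.\]
\end{theorem}

This in turn rests on an inequality for arbitrary solutions. Let
$Q=[0,1]\times B(0,N)$ and $Q^*=[0,1]\times B(0,4N)$. The \emph{interaction} of
$u_1$ and $u_2$ at resolution $1/K$ is
\[\cI_K=K^n\int_{Q^*}|u_2(t,x)|^2\int_{|x'-x|\le1/K}|u_1(t,x')|^2\,dx'\,dx\,dt .\]

\begin{theorem}\label{bil}
For each $\eps>0$ there is $\eta>0$ with the following property. Let
$u_i=U(t)f_i$, where $\|f_i\|_2\le1$ and $\hat f_1,\hat f_2$ are supported in
$B(0,N/10)$ and $B(Ne_1,N/10)$. Suppose that $\int_{Q^*}|u_1|^2+|u_2|^2\le E$ and
\[\cI_K\le\cI\max(K^{1/2},K^{3/2})\qquad(N^{-1+\eta}\le K\le N^{1-\eta}).\]
Then for every $M$,
\[\int_Q|u_1u_2|^{p/2}\lesssim_{\eps,M}N^\eps E^{1-1/\kappa}\cI^{1/\kappa}+N^{-M}.\]
\end{theorem}

Here is the idea of the proof when $n=3$. Suppose that a level set of $u_1$
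carries a fraction $\lambda$ of its mass. Refined decoupling allows interference
to raise the density of $u_1$ by a factor $\lambda^{-1/2}$ in each of the three
spatial directions. Interference along $e_1$ turns out to be free, because $u_2$
sweeps across it. This leaves $\lambda^{-1}$, and we can afford only
$\lambda^{-3/4}$.

The missing gain comes from the brooms of Wang \cite{Wa}, which build on the two
ends argument of Wolff and Tao \cite{Wo,Ta}. Her observation is that mass can
concentrate on a thin set only if many wave packets meet there, and that those
packets then fan out and spread the mass at their other end. We use this at every
scale. If the packets meet the level set at two ends of a time interval of length
$N^{-2m}$, then concentration at frequency $N^{m+s}$ creates a broom, which
obstructs concentration at frequency $N^{m-s}$ (Lemma~\ref{broom}). So the
midpoint of two scales of strong concentration cannot be a two-ended scale. A
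sumset inequality shows that there are few such scales, unless they essentially
form one interval. In that case the broom spreads the solution at a resolution
with $K<1$, and we gain the factor $K^{1/2}$ in the hypothesis.

\begin{remark}
Polynomial partitioning plays no role here. Combining refined decoupling with
two-ends Furstenberg estimates is the method of Wang and Wu \cite{WW1}. Our
multiscale bookkeeping is indebted to \cite{Gu} and to the entropy averages of
\cite{HS}. Section~\ref{sec:source} is an $L^2$ argument in the style of
C\'ordoba \cite{Co}. The example in Section~\ref{sec:main} is a relative of the
train tracks of Katz and Tao \cite{KaT}.
\end{remark}

\textbf{Plan of the paper.} Section~\ref{sec:prel} collects the tools.
Section~\ref{sec:str} states a structure lemma, whose proof is deferred to
Section~\ref{sec:pfstr}. Section~\ref{sec:easy} proves Theorem~\ref{bil} for
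$n\ge4$, and Sections~\ref{sec:broom} and~\ref{sec:three} prove it for $n=3$.
Theorems~\ref{thin} and~\ref{main} are proved in Sections~\ref{sec:source}
and~\ref{sec:main}.

\textbf{Notation.} We write $x=(x_1,x_\perp)$ and $y_+=\max(y,0)$. The centre of
a box $\theta$ is $c(\theta)$. A quantity is \emph{negligible} if it is
$O(N^{-M})$ with $M$ as large as we please. Negligible errors are omitted.

\section{Preliminaries}\label{sec:prel}

\subsection{Local mass}
For a solution $v$ and $z=(t,x)$, put
\[\MM_yv(z)=N^{ny}\int_{|x'-x|\le N^{-y+o(1)}}|v(t,x')|^2\,dx'.\]
On the larger side of an inequality, the $o(1)$ in the radius may be larger.

\begin{lemma}\label{loc}
Let $v$ have frequencies in $B(\xi_0,N^{k+o(1)})$, and let $y\le k$.
\begin{enumerate}
\item $|v(z)|^2\le N^{o(1)}\MM_kv(z)$.
\item $\MM_yv(t',x')\lesssim\MM_yv(t,x)$ if $|t'-t|\lesssim N^{-k-y}$ and
$|x'-x-(t'-t)\xi_0|\le N^{-y+o(1)}$.
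\item $\sum_\theta\MM_y(\psi_\theta(D)v)\lesssim\MM_yv$ if the $\psi_\theta$ are
bump functions adapted to finitely overlapping cubes of side at least $N^y$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (2) and (3), the operators involved have kernels that are negligible outside a
ball of radius $N^{-y+o(1)}$. Cut $v$ off and apply Plancherel's theorem. Part (1)
follows in the same way from Bernstein's inequality.
\end{proof}

\subsection{Three known theorems}
The first is a rescaled form of refined decoupling, which rests on \cite{BD}.

\begin{theorem}[{\cite[Theorem 4.2]{GIOW}}]\label{dec}
Let $\mathbb T$ be a set of tubes
$T=\{|t|\le1,\ |x-x_T-t\nu_T|\le1\}\subset\R^{1+d}$, where $|\nu_T|\le A$ and the
points $(x_T,\nu_T)$ are $1$-separated. Suppose that $|v_T|\le1$, that $v_T$
decays rapidly off $A^\eps T$, and that $\hat v_T(\omega,\xi)$ is supported where
$|\xi-\nu_T|+|\omega+|\xi|^2/2|\lesssim1$. If each point of $Y$ lies in at most
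$m$ of the sets $CA^\eps T$, where $m\ge1$, then
\[\int_Y\Big|\sum_Tv_T\Big|^{2+4/d}\lesssim_\eps A^{O(\eps)}m^{2/d}\,\#\mathbb T .\]
\end{theorem}

The second is the two-ends form of the Furstenberg estimate of Ren and Wang \cite{RW}.

\begin{theorem}[\cite{WW1,WW2}]\label{fur}
Let $0<\eps_2<\eps_1<1$. Consider a $\delta$-separated set of lines in $\R^2$ with
$O(\rho/\delta)$ lines in each ball of radius $\rho\ge\delta$ in the space of
lines. For each line let $Y(l)\subset B(0,1)$ be a union of $\delta$-balls along
$l$. Suppose that $|Y(l)|\ge\lambda\delta$, and that
$|Y(l)\cap B|\lesssim\delta^{\eps_2}|Y(l)|$ for all balls $B$ of radius
$\delta^{\eps_1}$. Then, for every $\eps>0$,
$|\bigcup Y(l)|\gtrsim\delta^{\eps+\eps_1/2}\lambda^{1/2}\sum|Y(l)|$.
\end{theorem}

The third is part of the continuous $3k-4$ theorem. In it, $|B+Y|$ is inner measure.

\begin{theorem}[\cite{dR}]\label{sum}
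Let $B,Y\subset\R$ be bounded measurable sets with $0<|B|\le|Y|$. If
$|B+Y|<|Y|+2|B|$, then $B+Y$ contains an interval of length $|B|+|Y|$.
\end{theorem}

\subsection{Entropy}
We work along a sequence $N\to\infty$ and pass to subsequences freely. Our
discrete random variables take $N^{O(1)}$ values. We write $\HH$ and $\II$ for
Shannon entropy and mutual information to base $N$, or for their limits. We say
that $Y$ \emph{determines} $Y'$ if each value of $Y$ is compatible with
$N^{o(1)}$ values of $Y'$. An event is \emph{typical} if its probability is $1-o(1)$.

Call $Y$ \emph{regular} if, for some $h$, it takes at most $N^{h+o(1)}$ values,
each with probability at most $N^{-h+o(1)}$. Then $\HH(Y)=h$. Regularity and the
value of $h$ survive conditioning on an event of probability $N^{-o(1)}$. By
pigeonholing the sizes of atoms and diagonalizing, one such conditioning makes all
finite tuples from a given countable family regular. We call this
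\emph{regularizing}. For regular variables, the conditional probability of the
observed value of $Y$ given $Y'$ is typically $N^{-\HH(Y|Y')+o(1)}$. In particular:
\begin{equation}\label{many}
\parbox{0.84\textwidth}{given a typical event, typically at least
$N^{\HH(Y|Y')-o(1)}$ values of $Y$ occur in it together with the observed value of $Y'$.}
\end{equation}

\begin{cor}\label{furent}
Let $P$ be a random point in a disk of radius $O(1)$ depending on a random
variable $W$, and let $\Lambda$ be a random line through $P$. Let $P_j,\Lambda_j$
be their discretizations at scale $N^{-j}$. Suppose that all these variables are
jointly regular, that $0<j'<j$, and that $\HH(P_{j'}|\Lambda_j,W)>0$. Then
\[\HH(P_j|W)\ge\inf_{0\le i\le j}\big(\HH(\Lambda_i|W)+j-i\big)
+\tfrac32\HH(P_j|\Lambda_j,W)-\tfrac12(j+j').\]
\end{cor}
\begin{proof}
Fix a typical $W$. Keep the typical pairs, and the lines that retain at least half
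of their probability. These lines have $N^{\HH(P_j|\Lambda_j,W)+o(1)}$ points each
and satisfy the two-ends hypothesis with $\eps_1=j'/j$. Take a maximal subfamily
with at most $N^{j-i}$ lines in every dyadic $N^{-i}$-cube. Its maximal saturated
cubes cover all the lines, and each has probability at most
$N^{-\HH(\Lambda_i|W)+o(1)}$. So the logarithm of its size is at least the
infimum, up to $o(1)$. Apply Theorem~\ref{fur}.
\end{proof}

\subsection{Some basic reductions}
Suppose that Theorem~\ref{bil} fails along a sequence $N\to\infty$, with $\eta$ a
power of $2$ that is small compared with $\eps$. We may assume that
$E=N^{e+o(1)}$ and $\cI=N^{\iota+o(1)}$ with $e,\iota$ finite. Put $k_0=1-2\eta$,
and split $u_1,u_2$ smoothly into pieces of frequency diameter $N^{k_0}$.

At the cost of a factor $N^{O(\eta)}$, we may keep one piece of each solution,
named $u$ and $\tilde u$ in some order, and a set $X\subset Q$ on which
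\[|u|^2=N^{\alpha+o(1)},\qquad|\tilde u|^2=N^{\tilde\alpha+o(1)},\qquad
\alpha\ge\tilde\alpha,\qquad|X|=N^{\chi+o(1)}.\]
After a Galilean transformation and a rotation, the frequencies of $u$ and
$\tilde u$ lie within $O(N^{k_0})$ of $0$ and $N'e_1$, where $N'\sim N$. We shall prove
\begin{equation}\label{goal}
\alpha+\tilde\alpha+\chi\le\iota+(\kappa-1)(e-\alpha-\chi).
\end{equation}
Since $\alpha\ge\tilde\alpha$, this gives
$\frac p4(\alpha+\tilde\alpha)+\chi\le(1-\frac1\kappa)e+\frac\iota\kappa$, which is
the desired contradiction.

\section{A structure lemma}\label{sec:str}

A \emph{level} is a dyadic rational number. Powers of $N$ that serve as side
lengths are rounded to powers of $2$. Given $(t,x,\xi)$, we use the following cells.
\begin{itemize}
\item $t_\sigma$ is the dyadic interval of length $N^{-\sigma_+}$ containing $t$.
\item $[x]_y$ is the dyadic cube of side $N^{-y}$ containing $x$.
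\item $\xi_k$ is the dyadic cube of side $N^k$ containing $\xi$.
\end{itemize}
For $0\le k\le k_0$ and $y\le k$, put
\[x^{(k)}=x-t\,c(\xi_k),\qquad\Omega_{k,y}=(\xi_k,\,t_{k+y},\,[x^{(k)}]_y).\]
Thus $\Omega_{k,y}$ is a box on which Lemma~\ref{loc}(2) applies, and
$\Omega_{y,y}$ is a wave packet. We often change frames: if $k'\le k$, then given
$(\xi_{k'},t_{k+y})$, the cubes $[x^{(k)}]_y$ and $[x^{(k')}]_y$ determine each
other, coordinate by coordinate. For $y'<y\le k$, put
\begin{align*}
h_k^\perp(y',y)&=\HH\big([x_\perp^{(k)}]_y\,\big|\,\Omega_{k,y'},t_{k+y}\big),\\
h_k^1(y',y)&=\HH\big([x_1^{(k)}]_y\,\big|\,\Omega_{k,y'},t_{k+y},[x_\perp^{(k)}]_y\big).
\end{align*}
For each shape of dyadic box $\theta$, fix a smooth partition of unity
$\psi_\theta$, and write $u_\theta=\psi_\theta(D)u$.

The next lemma attaches a random frequency to a random point of $X$. The number
$\alpha(y)$ records the size of the packets of level $y$, and $\gamma$ records the
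gain from interference in the directions orthogonal to $e_1$.

\begin{lemma}\label{struct}
There are a random triple $(t,x,\xi)$, regularized for all its discretizations
used below, numbers $\alpha(y)$ with $\alpha(k_0)=\alpha$, and nondecreasing
Lipschitz functions $\gamma,\beta$ on $[0,k_0]$, with the following properties. Put
\[L(y)=(n+2)y-\alpha(y)-\HH(\Omega_{y,y}).\]
Let $0\le y'<y\le k_0$ be levels, and let $\Delta$ denote the increment from $y'$ to $y$.
\begin{enumerate}
\item The law of $z=(t,x)$ is at most $N^{o(1)}$ times the uniform law on $X$.
For each level $k\in[0,k_0]$, some cube $\theta$ of side $N^k$ within $N^{k+o(1)}$
of $\xi$ has $\MM_ku_\theta(z)\ge N^{\alpha(k)-o(1)}$.
\item $\Delta\alpha-\HH(\xi_{y'}|\Omega_{y,y'},t_{2y})
\le\Delta y-h_y^1(y',y)+\min\{(n-1)\Delta y-h^\perp_y(y',y),\ \Delta\gamma\}$.
\item $\HH((\xi_\perp)_{y'}|\Omega_{y,y})\ge\Delta\gamma$.
\item $2\Delta\gamma\le(n-1)\Delta L$.
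\item If $n=3$, then $2\Delta\gamma\le\Delta L+5\Delta\beta$. Moreover, if
$y''\le2y'-y$ and $\Pi\subset\R^2$ is a strip of width $O(N^{y'})$ depending on
$\Omega_{y,y''}$, then $\PP(\xi_\perp\in\Pi)\le N^{-\Delta\beta+o(1)}$, uniformly
in the choice of strips.
\end{enumerate}
\end{lemma}

The function $L$ measures the loss of mass. It also controls how often a packet visits $X$.

\begin{cor}\label{energy}
We have $\HH(t_{2y}|\Omega_{y',y'})\ge2\Delta y-\Delta L$. In particular $L$ is
nondecreasing. Also $L(k_0)-L(0)\le e-\alpha-\chi$.
\end{cor}
\begin{proof}
Let $\mathcal C=(\Omega_{y,y'},t_{2y})$. Then
\[\HH(\Omega_{y,y})=\HH(\mathcal C)+h_y^\perp+h_y^1,\qquad
\HH(\Omega_{y',y'},t_{2y})=\HH(\mathcal C)+\HH(\xi_{y'}|\mathcal C).\]
Subtract and use (2). Next, (1) gives $\HH(\Omega_{k_0,k_0})\ge\chi+(n+2)k_0$, so
$L(k_0)\le-\alpha-\chi$. Finally, each of the $N^{\HH(\Omega_{0,0})+o(1)}$ unit
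tubes carries mass at least $N^{\alpha(0)-o(1)}$. Lemma~\ref{loc} then gives $-L(0)\le e$.
\end{proof}

\section{Summing over scales, and the easy cases}\label{sec:easy}

Let $a\le2\eta$ be a power of $2$. In this section and the next, $y$ and $k$ are
multiples of $a$ with $-k_0<y\le k_0$ and $y_+<k\le k_0$. We abbreviate
$h_k^\perp=h_k^\perp(y-a,y)$ and $h_k^1=h^1_k(y-a,y)$, and we put
\[\Omega=\Omega_{k,y-a},\quad v=\xi_{k-a},\quad
\mathsf p=(t_{k+y},[x_\perp^{(k)}]_y),\quad\mathsf l=(v,[x_\perp^{(k-a)}]_y).\]
After rescaling $\Omega$, the variables $\mathsf p$ and $\mathsf l$ describe a
point and a line through it at resolution $N^{-a}$. Let
$i_{k,y}=\II(\mathsf p;\mathsf l|\Omega)$. Changing frames gives
\begin{equation}\label{iky}
i_{k,y}=\II(\mathsf p;v|\Omega)+h^\perp_{k-a},\qquad
i_{k,y}\ge\II(\mathsf p;\mathsf l|\Omega,t_{k+y})=h_k^\perp .
\end{equation}
Define a step function $f_a:(-k_0,k_0]\to[0,n-1]$ as follows. On $(y-a,y]$, the
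value $af_a$ is the positive part of the least of the numbers
\[(n-1)a,\qquad(n-1)a-i_{k,y}\ \ (k>y_+),\qquad\gamma(y)-\gamma(y-a)\ \ (\text{if }y>0).\]
Let $\Psi(y)=\max(y/2,3y/2)$.

\begin{lemma}\label{chain}
For every $y_0\in a\Z\cap[-k_0,k_0]$,
\[\alpha+\tilde\alpha+\chi\le\iota+\Psi(y_0)+\int_{y_0}^{k_0}f_a .\]
\end{lemma}
\begin{proof}
For $y<0$ set $\alpha(y)=\alpha(0)+\HH(\Omega_{0,0}|\Omega_{0,y})+ny$. Put
\[\Gamma(y)=\alpha(y)+\sum_{k>y_+}\HH(\xi_{k-a}|\Omega_{k,y}),\qquad\text{so that }\Gamma(k_0)=\alpha .\]

\textbf{Step 1.} We claim that typically $\MM_yu(z)\ge N^{\Gamma(y)-o(1)}$.
Let $G_k(z)$ be the sum of $\MM_yu_\theta(z)$ over the cubes $\theta$ of side
$N^{y_+}$ within $N^{k+o(1)}$ of $\xi_k$. Typically
$G_{y_+}(z)\ge N^{\alpha(y)-o(1)}$, by Lemma~\ref{struct}(1), together with
\eqref{many} if $y<0$. By Lemma~\ref{loc}(2), a lower bound for $G_{k-a}$ at one
point of $\Omega_{k,y}$ holds throughout that box. By \eqref{many}, a typical
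lower bound for $G_{k-a}$ therefore gives one for $G_k$ that is larger by
$N^{\HH(\xi_{k-a}|\Omega_{k,y})-o(1)}$. The claim follows by induction and
Lemma~\ref{loc}(3).

\textbf{Step 2.} We claim that
\begin{equation}\label{incr}
\Gamma(y)-\Gamma(y-a)\le a-h^1_{k_0}+af_a(y).
\end{equation}
The left side equals $g-\sum_{k>y_+}\II(v;\Omega_{k,y}|\Omega)$, where
\[g\le na-h^1_{y_+}-h^\perp_{y_+},\qquad\text{and}\qquad
g\le a-h^1_y+\gamma(y)-\gamma(y-a)\quad\text{if }y>0.\]
For $y>0$ this is Lemma~\ref{struct}(2), and for $y\le0$ it is the definition of
$\alpha(y)$. Conditioning reduces entropy, so
\[\II(v;\Omega_{k,y}|\Omega)\ge\II(v;\mathsf p|\Omega)+h_k^1-h^1_{k-a}.\]
The terms $h_k^1-h_{k-a}^1$ telescope. By \eqref{iky}, the term
$\II(v;\mathsf p|\Omega)=i_{k,y}-h_{k-a}^\perp$ is nonnegative and is at least
$h_k^\perp-h^\perp_{k-a}$. Hence the sum of these terms is at least
$(i_{k,y}-h^\perp_{y_+})_+$ for each single $k$. This proves \eqref{incr}.

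\textbf{Step 3.} The second solution pays for the terms $a-h_{k_0}^1$. Let
$Z_y=(t_{1+y},[x]_y)$ and $\pi_y=[x-tN'e_1]_y$. Given $(Z_{y-a},\pi_y)$, the
interval $[x_1]_y$ determines $Z_y$. Since $1+y-a\ge k_0+y$, we get
$\HH(Z_y|Z_{y-a},\pi_y)\le h^1_{k_0}$.

Let $X'\subset X$ be the set where all the corresponding conditional probabilities
are at least $N^{-h^1_{k_0}-o(1)}$, and where the bound of Step 1 holds for $y_0$.
It is typical, so $|X'|=N^{\chi-o(1)}$. Let $X_y$ be the union of the cells $Z_y$
that meet $X'$, and put $J(y)=\int_{X_y}\MM_y\tilde u$.

Inside a cell $Z_{y-a}$, each value of $\pi_y$ defines a tube that is $N^a$ cells
long. At most $N^{h^1_{k_0}+o(1)}$ of these cells contain points of $X'$ with that
value. Lemma~\ref{loc}(2) applies to $\tilde u$ along the whole tube. Summing over
the tubes,
\[J(y)\le N^{h^1_{k_0}-a+o(1)}J(y-a).\]
By Lemma~\ref{loc}(1), $J(k_0)\ge N^{\tilde\alpha+\chi-o(1)}$. By Step 1 and the
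hypothesis with $K=N^{y_0-o(1)}$,
\[N^{\Gamma(y_0)}J(y_0)\le N^{o(1)}\int_{X_{y_0}}\MM_{y_0}u\,\MM_{y_0}\tilde u
\le N^{\iota+\Psi(y_0)+o(1)}.\]
Combine these bounds with \eqref{incr}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bil} for $n\ge4$]
Take $y_0=0$. By Lemma~\ref{struct}(4) and Corollary~\ref{energy},
$\int_0^{k_0}f_a\le\frac{n-1}2(e-\alpha-\chi)$. Since $\frac{n-1}2\le\kappa-1$ for
$n\ge4$, we obtain \eqref{goal}.
\end{proof}

\section{Brooms}\label{sec:broom}

Now let $n=3$. Let $f:[-k_0,k_0]\to[0,2]$ be a weak limit of $f_a$ along a
sequence $a\to0$. Extend $L$ to a nondecreasing function on $[0,k_0]$. Let $C$ be
the closure of the set of $m\in(0,k_0)$ at which $L'(m)$ exists and is less than $2$.

These are the two-ended scales. Indeed, let $\lambda=L'(m)/2<1$, and suppose that
$\sigma=k+y-a$ satisfies $\sigma=2m+O(a)$. The packet $\Omega_{\sigma/2,\sigma/2}$
determines $(\Omega,\mathsf l)$, because $y\le\sigma/2\le k-a$. So
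Corollary~\ref{energy} gives, as $a\to0$,
\begin{equation}\label{shade}
\HH(t_{\sigma+j}|\Omega,\mathsf l)\ge(1-\lambda)j-o(a)\qquad(0\le j\le a).
\end{equation}

\subsection{A broom spreads out}

\begin{lemma}\label{broom}
If $m\in C$, then $f(m+s)+f(m-s)\le2$ for almost every $s\in(0,k_0-m)$.
\end{lemma}
\begin{proof}
Translation is continuous in $L^1$, so we may assume that $L'(m)<2$. Fix a small
dyadic $\eps$. Let $\sigma\in a\Z$ be nearest to $2m$, let $k\ge\sigma/2+a$, and
let $y=\sigma-k+a$.

Let $\mathsf p'$ be a conditionally independent copy of $\mathsf p$ given
$(\Omega,\mathsf l)$. For small $a$, \eqref{shade} gives
$\HH(t_{\sigma+\eps a}|\Omega,\mathsf l)>0$. By regularity, the times of
$\mathsf p$ and $\mathsf p'$ typically differ by at least $N^{-\sigma-\eps a}$.
These two ends then leave only $O(N^{2\eps a})$ possibilities for $v_\perp$. Hence
\[i_{k,y}=\II(\mathsf p';\mathsf l|\Omega)\ge\II(\mathsf p';\mathsf l|\Omega,\mathsf p)
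\ge\HH(v_\perp|\Omega,\mathsf p)-2\eps a .\]
The last entropy is the size of the broom rooted at $\mathsf p$. By
Lemma~\ref{struct}(3) it is at least $\gamma(k)-\gamma(k-a)\ge af_a(k)$. Thus
$f_a(y)+f_a(k)\le2+2\eps$. The intervals $(y-a,y)$ and $(k-a,k)$ are reflections
of each other in $\sigma/2$. Let $a\to0$, and then $\eps\to0$.
\end{proof}

\subsection{Concentration at a two-ended scale}

\begin{lemma}\label{twoend}
We have $f(m)\le\frac34L'(m)$ for almost every $m$ with $L'(m)<2$.
\end{lemma}
\begin{proof}
Let $L,\gamma,\beta$ be differentiable at $m$. Put $\lambda=L'(m)/2<1$ and
$s=\gamma'(m)$. Fix a large integer $B$, and let $k\in a\Z$ be nearest to $m$. Let
$\bar f_a(m)$ be the average of $f_a(y)$ over $y=k-2a,\dots,k-(B+1)a$. The
functions $\bar f_a$ also converge weakly to $f$. So it suffices to show that
\begin{equation}\label{avg}
\limsup_{B\to\infty}\ \limsup_{a\to0}\bar f_a(m)\le\tfrac32\lambda .
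\end{equation}
This is clear if $s\le\frac32\lambda$. Assume that $s>\frac32\lambda$. Then
$\beta'(m)>0$ by Lemma~\ref{struct}(5). Fix a small dyadic $\eps<1-\lambda$, and
let $a$ be small. Constants may now depend on $s$ and $\lambda$.

\textbf{Step 1: many directions.} Put $\Omega_*=\Omega_{k,k-2a}$. Adjoin a
conditionally independent copy $v'$ of $v$ given $\Omega_*$, and regularize the
variables defined below. Let $\mathsf v=N^{-k}c(v)_\perp$, define $\mathsf v'$
likewise, and let $\mathsf e$ be the direction of $\mathsf v-\mathsf v'$. Write
$\mathsf e_j$ for its discretization at scale $N^{-j}$. We claim that
\begin{equation}\label{rad}
\HH(\mathsf e_j|\Omega_*,v')\ge\tfrac12sj-O(\eps a)\qquad(0\le j\le a).
\end{equation}
Let $v''$ be a conditionally independent copy of $v'$ given $(\Omega_*,v)$. On a
typical event, the law of $(\Omega_*,v,v',v'')$ is at most $N^{o(1)}$ times the
law in which $v,v',v''$ are conditionally independent given $\Omega_*$. Since
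$\beta(k)>\beta(k-\eps a)$, Lemma~\ref{struct}(5) shows that typically
\[|\mathsf v-\mathsf v'|,\quad|\mathsf v'-\mathsf v''|,\quad
\operatorname{dist}(\mathsf v,\text{line through }\mathsf v',\mathsf v'')\ \ge\ N^{-\eps a}.\]
The directions from $\mathsf v'$ and $\mathsf v''$ to $\mathsf v$, known to within
$N^{-j}$, then locate $\mathsf v$ to within $N^{-j+O(\eps a)}$. So twice the left
side of \eqref{rad} is at least $\HH((\xi_\perp)_{k-j}|\Omega_*)-O(\eps a)$.
Now \eqref{rad} follows from Lemma~\ref{struct}(3).

\textbf{Step 2: projection along $v'$.} The numbers
$\II(\Omega_{k,y};v,v'|\Omega_{k,y-a})$ have sum at most $6a$. Thus all but
$6\eps^{-2}$ of them are at most $\eps^2a$. Fix $y$ for which this holds. Put
\[W=(\Omega,v'),\qquad P=N^{y-a}(x-t\,c(v'))_\perp,\]
and let $\Lambda$ be the line through $P$ in direction $\mathsf e$. Given $W$, the
point $P$ lies in a disk of radius $O(1)$, and $\mathsf l$ determines $\Lambda_a$.
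Given $(W,\mathsf l)$, the cell $P_j$ typically determines $t_{\sigma+j-\eps a}$.
Conditioning on $v'$ lowers the entropy in \eqref{shade} by at most $\eps^2a$, by
the choice of $y$. Hence
\[\HH(P_j|\Lambda_a,W)\ge(1-\lambda)(j-\eps a)-\eps^2a-o(a).\]
This is positive for $j=2\eps a$. So Corollary~\ref{furent} applies with
$j'=2\eps a$, and $\HH(P_j|\Lambda_j,W)\ge(1-\lambda)j-O(\eps a)$.

\textbf{Step 3: two applications of the Furstenberg estimate.} Choose a level
$j\in[0,a]$ that minimizes $\HH(\Lambda_j|W)-j$ to within $\eps a$. If
$j>2\eps a$, then Corollary~\ref{furent} gives
\[\HH(\Lambda_j|P_j,W)=\HH(\Lambda_j|W)+\HH(P_j|\Lambda_j,W)-\HH(P_j|W)
\le\tfrac12\lambda j+O(\eps a).\]
Since $(\Omega_*,v')$ determines $(P_j,W)$, the left side is at least
$\frac12sj-O(\eps a)$ by \eqref{rad}. As $s>\lambda$, we conclude that
$j=O(\eps a)$. Therefore $\HH(\Lambda_i|W)\ge i-O(\eps a)$ for all $i\le a$.
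Now apply Corollary~\ref{furent} with $j=a$:
\[\HH(P_a|W)\ge2a-\tfrac32\lambda a-O(\eps a).\]
Before regularizing, $(\Omega_*,v')$ had the same law as $(\Omega_*,v)$. So
$\HH(P_a|W)=h_{k-a}^\perp\le i_{k,y}$, and $f_a(y)\le\frac32\lambda+O(\eps)$.
This proves \eqref{avg}.
\end{proof}

\section{Proof of Theorem~\ref{bil} in $\R^3$}\label{sec:three}

Let $A=(0,k_0)\setminus C$. By Lemma~\ref{broom}, if $y,y'>0$ are Lebesgue points
of $f$ with $f(y)+f(y')>2$, then their midpoint is not in $C$. Call a component of
an open set $A'$ \emph{dominant} if its length exceeds $\frac34|A'|$.

\begin{lemma}\label{dom}
Let $A'$ be the intersection of $A$ with an open interval. If
$\int_{A'}(f-\frac32)>0$, then $A'$ has a dominant component.
\end{lemma}
\begin{proof}
Let $B_s$ and $Y_s$ be the sets of Lebesgue points in $A'$ at which $f>1+s$ and
$f>1-s$. Then $\int_{A'}f=\int_0^1(|B_s|+|Y_s|)\,ds$. Choose $s$ with
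$|B_s|+|Y_s|>\frac32|A'|$. Then $|B_s|>\frac12|A'|$. Since
$\frac12(B_s+Y_s)\subset A'$, we have $|B_s+Y_s|\le2|A'|<|Y_s|+2|B_s|$.
Apply Theorem~\ref{sum}.
\end{proof}

\begin{lemma}\label{comb}
For some $y_0\in[-k_0,k_0]$,
$\ \Psi(y_0)+\int_{y_0}^{k_0}f\le\frac32|A|+\int_Cf$.
\end{lemma}
\begin{proof}
Let $k$ be the least maximizer of $\Phi(k)=\int_{A\cap(0,k)}(f-\frac32)$ on
$[0,k_0]$. It suffices to find $y_0$ with
\begin{equation}\label{need}
\Psi(y_0)+\int_{y_0}^0f+\Phi(k)\le0,
\end{equation}
where the integral is oriented. If $k=0$, take $y_0=0$.

Otherwise Lemma~\ref{dom} shows that $A\cap(k',k)$ has a dominant component for
every $0\le k'<k$. Let $(m,m_1)$ be the one for $k'=0$. If
$g_1=|A\cap(m_1,k)|$ were positive, there would be no dominant component for
$k'=m_1-g_1$. So $g_1=0$, and $m_1=k$ by minimality. Put $g=|A\cap(0,m)|$. Then $k-m>3g$.

If $m=0$, then $y_0=k$ satisfies \eqref{need}. If $m>0$, then $m\in C$. Let $m'$ be
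the least element of $C$ with $m'\ge(m+g)/2$. Then $g\le2m'-m\le3g$. It follows
that $2m'<k$ and that $A\cap(0,2m')$ has no dominant component. Thus
$\Phi(2m')\le0$. Take $y_0=2m'-k<0$. Lemma~\ref{broom} at $m'$ gives
\[\int_{y_0}^0f+\int_{2m'}^kf\le2|y_0|.\]
So the left side of \eqref{need} is at most $(-\frac12+2-\frac32)|y_0|=0$.
\end{proof}

We have $L'\ge2$ almost everywhere on $A$. Almost everywhere on $C$ we have
$f\le1$, by the midpoint property with $y=y'$. Together with Lemma~\ref{twoend},
this gives $f\le\frac34L'$ almost everywhere on $C$. Hence
\[\tfrac32|A|+\int_Cf\le\tfrac34\int_0^{k_0}L'\le\tfrac34(e-\alpha-\chi).\]
Letting $a\to0$, Lemma~\ref{chain} holds with $f$ in place of $f_a$, for all $y_0$
by continuity. Since $\kappa-1=\frac34$, Lemma~\ref{comb} yields \eqref{goal}. \qed

\section{Estimating the interaction}\label{sec:source}

In this section we prove Theorem~\ref{thin}. Put $E=\delta^{n+2}|S|$ and
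$b=\delta^{n+3}$. The symbol $\lessapprox$ allows powers of $\log(1/\delta)$. The
dispersive estimate gives $\int_2^3\!\int|u|^p\lesssim|S|^p$, so we may assume that
$\delta$ is small and $|S|\ge\delta^{O(1)}$.

\subsection{Mass in balls}
For $z=(s,\zeta)$, let $u_z(t,x)=(2\pi i(t-s))^{-n/2}e^{i|x-\zeta|^2/2(t-s)}$, so
that $u=\int F(z)u_z\,dz$. Given $z,z'$, put $h=|s-s'|$, and let $x=\Lambda(t)$ be
the line through them. Up to a constant, the phase of $u_z\bar u_{z'}$ is
\[\mu(t)|x-\Lambda(t)|^2,\qquad\mu(t)=\frac{s-s'}{2(t-s)(t-s')}.\]
If $|t-s|\sim|t-s'|\sim d$, evaluating a Gaussian integral gives
\begin{equation}\label{gauss}
\Big|\int e^{-|x'-x|^2/\rho^2}u_z\bar u_{z'}(t,x')\,dx'\Big|
\lesssim\min\big((\rho/d)^n,h^{-n/2}\big)\,e^{-c|x-\Lambda(t)|^2/W^2},
\end{equation}
where $W=\rho+d^2/(\rho h)$. Let $M_t(x,\rho)=\int e^{-|x'-x|^2/\rho^2}|u(t,x')|^2dx'$.

\begin{lemma}\label{mass}
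For $\rho\ge1$ and $t\in[-1,3]$,
\[\|u(t)\|_2^2\lesssim E,\quad M_t(x,\rho)\lessapprox b\min(\rho,\delta^{-1}),\quad
\int_{-1}^3\!\int M_t(x,\rho)|u|^2\,dx\,dt\lessapprox\rho^2\delta bE .\]
\end{lemma}
\begin{proof}
The first bound follows by integrating $\min(\delta^n,\delta^{2n}h^{-n/2})$ over
$s,s'\in S$. For the others, fix $t$ and split the source into the part with
$|t-s|\le\rho\delta$ and the parts with $|t-s|\sim d\ge\rho\delta$. There are
$\lessapprox1$ parts, and we may treat them separately.

The first part has total mass
$\lesssim\delta^{n+2}|S\cap[t-\rho\delta,t+\rho\delta]|\lesssim\rho b$, which gives
both bounds for it. For the others, \eqref{gauss} gives
$M_t\lesssim\delta^{2n}d(\rho/d)^{n-2}\lesssim\rho b$. Using \eqref{gauss} again,
and then the second bound on a ball of radius $W$, we get
\begin{align*}
\int M_t|u|^2dx&\lessapprox\delta^{2n}|S\cap[t-2d,t+2d]|\,b
\int_0^1\min\big((\rho/d)^n,h^{-n/2}\big)\min(W,\delta^{-1})\,dh\\
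&\lessapprox|S\cap[t-2d,t+2d]|\,\rho^2b^2/d .
\end{align*}
Integrate in $t$, and note that $b|S|=\delta E$.
\end{proof}

\subsection{Reduction to boxes}
We use a Whitney decomposition as in \cite{TVV}. Take a smooth partition of unity
$\psi(\xi-\nu)$, $\nu\in\Z^n$, and a large constant $C_0$. Put
\[m_N(\xi,\xi')=\sum_{|\nu-\nu'|\le C_0}\psi(\xi/N-\nu)\psi(\xi'/N-\nu').\]
Then $m_{2N}-m_N=m_{2N}(1-m_N)$. We telescope from $N\sim\delta^{-\eps}$. This writes
$u^2$ as a diagonal part plus a sum of products $u_1u_2$, where $u_i=\psi_i(D)u$.
After renaming $N$ by a constant factor, $\psi_i$ is a bump function on
$B(\xi_i,N/1000)$ and $|\xi_1-\xi_2|=N$. For fixed $N$ the products have finitely
overlapping Fourier supports. Since $1\le p/2\le2$, it suffices to bound
$\sum\int|u_1u_2|^{p/2}$ for each $N$.

Tao's theorem \cite{Ta} states that
$\|u_1u_2\|_{L^s}\lesssim N^{n-(n+2)/s}\|u_1(0)\|_2\|u_2(0)\|_2$ for
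$s>\frac{n+3}{n+1}$. Since $p/2<\frac{n+2}n$, interpolation with the trivial $L^1$
bound on $[2,3]\times\R^n$ gains a power of $N$ in $L^{p/2}$. This disposes of
$N\ge\delta^{-C}$, with $C=C(n)$. So fix $\delta^{-\eps}\lesssim N\le\delta^{-C}$.

A \emph{box} $\cT$ consists of a pair $(\psi_1,\psi_2)$ and a line
$\ell_\cT(t)=x_0+t\xi_1$, with $x_0\in\frac Nn\Z^n$. Let $E_\cT$ be the integral of
$|u_1|^2+|u_2|^2$ over $\{2\le t\le3,\ |x-\ell_\cT(t)|\le CN\}$. Then
$\sum E_\cT\lesssim E$. By Bernstein's inequality we may discard the boxes for which
$E_\cT$ is less than a high power of $\delta$. Only $\delta^{-O(1)}$ boxes remain, so
negligible errors can be summed. By Lemma~\ref{loc}, with a radius that can here be
taken to be $O(N)$, for $s\in[-1,3]$,
\begin{equation}\label{transport}
\sum_{\cT:\,|\ell_\cT(s)-x|\lesssim N}E_\cT\lesssim M_s(x,CN)\lessapprox Nb .
\end{equation}

For the diagonal part, define boxes in the same way with $\psi_1=\psi_2$ and
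$N\sim\delta^{-\eps}$. Let $\delta^nw_\cT$ be the integral of $|F|$ over the
$O(N)$-neighbourhood of $\ell_\cT$. Then $w_\cT\le1$, and
$|u_1|\lesssim N^n\delta^nw_\cT$ near $\ell_\cT$. By \eqref{transport},
$\sum E_\cT w_\cT\lessapprox N\delta E$. So the diagonal part contributes at most
$N^{O(1)}E\delta^{2n/\kappa+\min(1,2/\kappa)}$, which is acceptable because
$\kappa\ge\frac32$.

For the other boxes put $H_\cT=\int_{-1}^3M_s(\ell_\cT(s),CN)\,ds$. By
\eqref{transport} and Lemma~\ref{mass}, $\sum E_\cT H_\cT\lessapprox N^2\delta bE$.
The \emph{class} of $\cT$ is the least dyadic $J\ge1$ with $H_\cT\le JN^2\delta b$.
There are $\lessapprox1$ classes. From now on, sums over $\cT$ run over one class, so
\begin{equation}\label{class}
\sum E_\cT\lessapprox E/J .
\end{equation}
Consider the boxes whose lines pass within $O(N)$ of a given source point, with
velocities in a given ball of radius $V\ge N$. These lines stay within $O(N)$ of
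one another for a time $N/V$. Integrating \eqref{transport} over that time, and
using $H_\cT$ for one of the boxes, we find that they satisfy
\begin{equation}\label{frost}
\sum E_\cT\lessapprox Nb\min(1,JV\delta).
\end{equation}

\subsection{Integrals along a line}
Let $R=\max(K,1/K)$ and $W=1/K+K/h$. Divide $[2,3]$ into intervals $I$ of length
about $\min(1,K^{-2})$. We say that a line $\ell$ \emph{hits} $\Lambda$ if
$|\ell(t)-\Lambda(t)|\le W\log(1/\delta)$ for some $t\in[2,3]$.

\begin{lemma}\label{kernel}
Let $R\le N/\log^2(1/\delta)$, $s,s'\in[0,1]$ and $|\zeta-\ell(s)|\sim N$. Then
\[\sum_I\sup_{|x_0|\lesssim R}\Big|\int_I\!\int K^ne^{-K^2|x-x_0-\ell(t)|^2}u_z\bar u_{z'}\,dx\,dt\Big|
\lessapprox\frac{\max(1,K)}{N\sqrt h}\min\Big(1,\frac{K^2}h\Big),\]
and the left side is negligible unless $\ell$ hits $\Lambda$.
\end{lemma}
\begin{proof}
The last claim follows from \eqref{gauss}. Suppose that $\ell$ hits $\Lambda$, and
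put $D=\ell-\Lambda$. If $h\ge K^2$, then $W\sim1/K$ and $|D'|\sim N$. Then
\eqref{gauss} gives the bound $(K^2/h)^{n/2}/(KN)$, which suffices.

Let $h\le K^2$. Write $x=\ell(t)+x'$. Only $|x'|\lesssim R\log(1/\delta)$ matters.
Up to a term independent of $t$, the phase is
\[\phi_{x'}(t)=\mu(t)|D(t)+x'|^2=\frac{|D(s)+x'|^2}{2(t-s)}-\frac{|D(s')+x'|^2}{2(t-s')}+\text{const}.\]
In the variable $1/(t-s')$, its second derivative has size $N^2h$. Van der Corput's
lemma bounds each integral over $I$ by $O((N^2h)^{-1/2})$. This settles $K\le1$.

Let $K>1$. We have $|D|+|D'|\lessapprox N+K/h$, so
$|\phi_{x'}'-\phi_0'|\le\Xi$ for some $\Xi\lessapprox NKh+K^2$. The set where
$|\phi_0'|\le C\Xi$ lies in an interval of length $O(\Xi/N^2h)$. On the intervals
$I$ inside it use the trivial bound, and on the $O(1)$ intervals near its endpoints
use van der Corput's lemma. On the $j$th interval beyond these,
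$|\phi_{x'}'|\gtrsim jK^{-2}N^2h$, and we integrate by parts. The total is
\[\lessapprox(N^2h)^{-1/2}+K/N+K^2/(N^2h).\]
It is also $O(1)$. Hence it is $\lessapprox K/(N\sqrt h)$.
\end{proof}

Suppose that $N_\ell=|\ell'-\xi_i|\in[N/20,20N]$. Within distance $N/1000$ of $\ell$,
and for $t\in[2,3]$, only source points with
$N_\ell/2\le|\zeta-\ell(s)|\le4N_\ell$ contribute to $u_i$. Restrict $F$ to these
points. If $K\le N^{1-\eta}$, we may then drop the multiplier $\psi_i(D)$ from a
Gaussian average of $|u_i|^2$, at the cost of doubling the width of the Gaussian.
So Lemma~\ref{kernel} applies to such averages. In particular, for
$1\le\rho\le N/\log^2(1/\delta)$, integration over $z,z'$ gives
\begin{equation}\label{hair}
\int_2^3\!\int e^{-|x-\ell(t)|^2/\rho^2}|u_i|^2\lessapprox\delta^{2n}\rho^{n-1}/N .
\end{equation}

\subsection{Double counting}
Let $\cI_{K,\cT}$ be the interaction of $u_1,u_2$ on
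$\{2\le t\le3,\ |x-\ell_\cT(t)|\le4N\}$.

\begin{lemma}\label{count}
If $R\le N^{1-\eta}$, then
$\sum_\cT\cI_{K,\cT}\lessapprox\max(K^{1/2},K^{3/2})\,J^{1/2}E\,\delta^{2n+3/2}$.
\end{lemma}
\begin{proof}
Fix $\cT$, and split $u_2$ smoothly into pieces $u_{2,\theta}$, where $\theta$ has
side $\max(1,K)$. Let $\varphi(x)=(1+|x|)^{-M}$ with $M$ large, and let $t_I\in I$.
By local orthogonality and Lemma~\ref{loc}(2), for $t\in I$ the average of
$|u_2(t)|^2$ on $B(x,1/K)$ is $\lesssim\sum_\theta g_{\theta,I}(x-tc(\theta))$, where
\[g_{\theta,I}(x_0)=\big(|u_{2,\theta}(t_I)|^2*K^n\varphi(K\cdot)\big)(x_0+t_Ic(\theta)).\]
A \emph{tube} $T$ consists of a cube $\theta$ and a cube of side $R$ of values of
$x_0$. Let $\ell_T$ be its central line, and let $m_T$ be the largest, over $I$, of
the integrals of $g_{\theta,I}$ on that cube. Only tubes within $O(N)$ of
$\ell_\cT$ matter. Since $\theta$ has side at most $R$, for all $t\in[2,3]$, all
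$x$ and all $\rho\ge R$ we have
\begin{equation}\label{tubes}
\sum_{T:\,|\ell_T(t)-x|\le\rho}m_T\lesssim\int|u_2(t,x')|^2\varphi\Big(\frac{x'-x}\rho\Big)dx',
\qquad\sum_Tm_T\lesssim E_\cT .
\end{equation}
Expand $|u_1|^2$ along each tube and apply Lemma~\ref{kernel}. This gives
\begin{equation}\label{pairs}
\cI_{K,\cT}\lessapprox\frac{\max(1,K)}N\iint\frac{|F(z)F(z')|}{\sqrt h}
\min\Big(1,\frac{K^2}h\Big)\,m_\cT(z,z')\,dz\,dz'.
\end{equation}
Here $m_\cT(z,z')$ is the sum of $m_T$ over the tubes that hit $\Lambda$ and have
$N/3\le|\zeta-\ell_T(s)|\le5N$.

We claim that $m_\cT(z,z')\lessapprox\min(E_\cT,Wb)$. Since
$E_\cT\lessapprox b\min(N,\delta^{-1})$, we may assume that $W\le\delta^{-1}$ and
$W\le N/\log^4(1/\delta)$. If some tube is counted, then
$|\Lambda'-\xi_2|\in[N/20,20N]$. Each counted tube stays within
$2W\log(1/\delta)$ of $\Lambda$ for a time $\gtrsim W/N$. Integrate \eqref{tubes},
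and apply \eqref{hair} to translates of $\Lambda$. We get
$m_\cT(z,z')\lessapprox\delta^{2n}W^{n-2}\le Wb$, as claimed.

Now fix $z,z'$. If $m_\cT(z,z')\ne0$, then $|\ell_\cT(s)-\zeta|\lesssim N$ and
$|\ell_\cT'-\Lambda'|\lessapprox N+W$. If $W\ge N$, use \eqref{frost}. If $W\le N$,
there are $\lessapprox1$ such boxes, and each contributes
$\lessapprox\min(JN^2\delta b,Wb)$. In both cases
\[\sum_\cT m_\cT(z,z')\lessapprox Nb\min(1,JW\delta)^{1/2}.\]
Also $\min(1,K^2/h)\,W^{1/2}\lesssim(K/h)^{1/2}$. So the sum of \eqref{pairs} over $\cT$ is
\[\lessapprox\max(1,K)\,b\,\delta^{2n}|S|\int_0^1\min\Big(1,\frac{JK\delta}h\Big)^{1/2}\frac{dh}{\sqrt h}
\lessapprox\max(1,K)(JK\delta)^{1/2}\delta^{2n+1}E .\qedhere\]
\end{proof}

Apply Theorem~\ref{bil} to each box, with $\cI$ a constant multiple of the sum of
$\cI_{K,\cT}/\max(K^{1/2},K^{3/2})$ over dyadic $K$. By H\"older's inequality,
\eqref{class} and Lemma~\ref{count}, our class contributes
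\[\lessapprox N^\eps(E/J)^{1-1/\kappa}\big(J^{1/2}E\delta^{2n+3/2}\big)^{1/\kappa}
\le N^\eps E\,\delta^{(2n+3/2)/\kappa}.\]
This proves Theorem~\ref{thin}. \qed

\section{Proof of Theorem~\ref{main}}\label{sec:main}

\subsection{Sufficiency}
By a \emph{local estimate} we mean \eqref{str} with $s\in[0,1]$ and $t\in[2,3]$.
Define $\tilde p$ by $\sigma(p,\tilde p)=1$. Theorem~\ref{thin} says that
$\|u\|_p\lesssim\delta^{n/\tilde p'-\eps}|S|^{1/p}$.

Let $p<\tilde r<\tilde p$ and $\|F(s)\|_{\tilde r'}\le1_S(s)$. Split each $F(s)$ by
its decreasing rearrangement into pieces of height $O(\delta^{-n/\tilde r'})$ on sets
of measure $\delta^n$, with $\delta$ dyadic. Use Theorem~\ref{thin} for $\delta<1$ and
the dispersive estimate for $\delta\ge1$. Both series converge, and
$\|u\|_p\lesssim|S|^{1/p}$. So a local estimate holds with $q=r=p$, this
$\tilde r$, and any $\tilde q'>p$.

Record a local estimate by the triple $(\frac1r,\frac1{\tilde r};\frac1q+\frac1{\tilde q})$.
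We have found triples arbitrarily close to $(\frac1p,\frac1{\tilde p};1)$. The
dispersive estimate, conservation of mass, and the dual of the estimate
$\|U(t)f\|_{L^2_tL^{2n/(n-2)}_x}\lesssim\|f\|_2$ from \cite{KT} give
\[(0,0;0),\qquad(\tfrac12,\tfrac12;0),\qquad(\tfrac12,\tfrac12-\tfrac1n;\tfrac12).\]
The third entry is less than $\sigma$ at the origin, and it equals $\sigma$ at the
other three points. The line $\frac{2n-1}r-\frac{2n}{\tilde r}=\frac32$ passes through
$(\frac12,\frac12-\frac1n)$ and $(\frac1p,\frac1{\tilde p})$. Hence a pair satisfying the
hypotheses is a convex combination of the four points, with positive weight at the
origin. Interpolation gives a local estimate for it with time exponents satisfying
$\frac1{q_1}+\frac1{\tilde q_1}<\sigma$.

Choose $q<q_1$ and $\tilde q<\tilde q_1$ with \eqref{scal}. We pass to the global
estimate in the manner of \cite{Fo}. We have
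\[1_{s<t}=c\int_0^\infty\!\!\int_\R1_{[0,1]}\Big(\frac{s-\tau}\rho\Big)
1_{[2,3]}\Big(\frac{t-\tau}\rho\Big)\frac{d\tau\,d\rho}{\rho^2}.\]
Rescaling the local estimate therefore gives
\[\Big|\iint_{s<t}\langle U(t-s)F(s),G(t)\rangle\Big|\lesssim\iint|t-s|^{-\sigma}F^*(s)G^*(t).\]
Here $F^*$ is the maximal function formed from $L^{\tilde q_1'}$ averages of
$\|F(s)\|_{\tilde r'}$, and $G^*$ is formed from $L^{q_1'}$ averages of
$\|G(t)\|_{r'}$. The Hardy--Littlewood--Sobolev inequality and the maximal theorem
give \eqref{str}.

\subsection{Necessity}
Let $B$ be a large integer, let $R=B^4$, and let $c>0$ be small. Consider the points
\[z_{ijk}=\big(i+Bj+B^2k,\ \tfrac12(i+2Bj)e_1\big),\qquad0\le i,j<cB,\quad0\le k<cB^2 .\]
Let $F_k=\sum_{i,j}1_{B(z_{ijk},c)}$ and $F=\sum_k\pm F_k$. The times are distinct
integers, so the right side of \eqref{str} is $O(R^{1-1/\tilde q})$. Let $v_k$ be
the solution generated by $F_k$.

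Let $t\in[R,2R]$, $|x|\lesssim R$ and $\xi^k=x/(t-B^2k)$. By Taylor expansion, the
phases of $u_{z_{ijk}}$ and $u_{z_{00k}}$ at $(t,x)$ differ by
\[\tfrac12iq_1(\xi^k)+\tfrac12Bjq_2(\xi^k)+O(c),\qquad
q_1(\xi)=|\xi|^2-\xi_1,\quad q_2(\xi)=|\xi|^2-2\xi_1 .\]
The set
\[\Sigma=\{\xi:\ \tfrac14\le\xi_1\le\tfrac34,\ \ |q_1|\le B^{-1},\ \
\operatorname{dist}(Bq_2,4\pi\Z)\le B^{-1}\}\]
has measure $\sim B^{-2}$, because $\nabla q_1$ and $\nabla q_2$ are independent there.
The point of the construction is the identity
\[q_2((1+\eps)\xi)=q_2(\xi)+2\eps q_1(\xi)+\eps^2|\xi|^2 .\]
On $\Sigma$, a dilation by $1+O(B^{-1})$ thus changes $q_1$ by $O(B^{-1})$, but
changes $q_2$ by only $O(B^{-2})$. So if $\xi^{k_1}\in\Sigma$, then
$|v_k(t,x)|\gtrsim B^2R^{-n/2}$ for all $k$ with $|k-k_1|\le B$.

Divide the indices $k$ into $\sim B$ groups of length $B$. Since $r\ge2$,
\[\int\Big(\sum_k|v_k(t,x)|^2\Big)^{r/2}dx\gtrsim B\cdot R^nB^{-2}\cdot(B^5R^{-n})^{r/2}.\]
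By Khintchine's inequality, \eqref{str} requires
$\frac1q+\frac{n-1/4}r+\frac58-\frac n2\le1-\frac1{\tilde q}$. In view of
\eqref{scal}, this is $\frac{2n-1}r-\frac{2n}{\tilde r}\le\frac32$. \qed

\section{Proof of Lemma~\ref{struct}}\label{sec:pfstr}

Fix a small power of two $\tau$. We build a chain with $O(1/\tau)$ steps. Each step
has errors $O(\tau^2)$ in the exponents once $N$ is large. We omit these errors, and
here ``determines'' allows $N^{O(\tau^2)}$ values. At the end we let $\tau\to0$
slowly with $N$.

\subsection{A chain of wave packets}
A frequency box of generation $2j$ is a dyadic cube of side $N^{j\tau}$. One of
generation $2j-1$ is the same, except that its side in the direction $e_1$ is
$N^{(j-1)\tau}$. So $d_i$ sides shrink between generations $i$ and $i-1$, where
$d_i=1$ for even $i$ and $d_i=n-1$ for odd $i$.

A \emph{packet} $P=(\theta,I,q)$ of generation $2j$ or $2j-1$ consists of a box
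$\theta$, a dyadic interval $I$ of length $N^{-2j\tau}$ with left endpoint $t_I$, and
a dyadic box $q$ dual to $\theta$. We identify it with
$\{t\in I,\ x-tc(\theta)\in q\}$. Let $\|P\|$ be the maximum of $|u_\theta|$ on
$N^{\tau^2}P$ at time $t_I$, attained at the point $z(P)$.

Let $P$ have generation $i$, and use primes for generation $i-1$. Let $I'\supset I$.
Take a Schwartz partition of unity $\chi_{q'}$ adapted to the slices of the packets
$P'=(\theta',I',q')$ at time $t_{I'}$, with Fourier support in
$\theta'-c(\theta')$. Then
\[u_\theta=\sum_{P'}u_{P'},\qquad
u_{P'}=U(t-t_{I'})\psi_\theta(D)\big[\chi_{q'}u_{\theta'}(t_{I'})\big].\]
During $I'$, the function $u_{P'}$ is $O(\|P'\|)$ and is negligible off
$N^{\tau^2}P'$. For a family $\cS$, write $u_\cS=\sum_{P'\in\cS}u_{P'}$.

We attach two boxes to $P$. The small box $b(P)$ is obtained by enlarging $q$ to the
shape of $q'$. The big box $B(P)$ is obtained by enlarging $I$ to $I'$, and $q$ to a
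cube of side $N^{(2-j)\tau}$. Both retain the label $\theta$. We say that $P'$ is
\emph{present} at $P$ if $N^{2\tau^2}P'$ meets $b(P)$.

Choose $z$ uniformly in $X$. Let $P_{2k_0/\tau}$ be a packet through $z$ with
$\|P_{2k_0/\tau}\|^2\ge N^\alpha$. Suppose that $P_i$ has been chosen, with
$\|P_i\|^2\ge N^{\alpha_i}$. Sort the packets $P'$ by amplitude, and pigeonhole. We get
numbers $\alpha_{i-1},D_i$ and, for each big box, a family $\cS=\cS(B)$ of packets with
$\|P'\|^2\sim N^{\alpha_{i-1}}$. For a proportion $(\log N)^{-O_\tau(1)}$ of the outcomes,
\begin{equation}\label{select}
|u_\cS(z(P_i))|^2\ge N^{\alpha_i},\qquad
\#\{P'\in\cS\text{ present at }P_i\}\sim N^{D_i}.
\end{equation}
We discard the other outcomes.

For odd $i$ we refine this choice. Give $P'\in\cS(B)$ the weight
\[N^{-D_i}\,\PP(P_i\text{ is retained and }P'\text{ is present at }P_i\mid B(P_i)=B),\]
computed before discarding. The total weight is $O(1)$. Sort the packets by their
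dyadic weight $\omega$.

If $n=3$, also remove repeatedly a heaviest set of packets whose centres
$c(\theta')_\perp$ lie in a strip of width $N^{(j-1)\tau}$. Sort the removed sets by
their dyadic weight $N^{-\beta_i}$. In both sortings, weights below a fixed large
negative power of $N$ form a single class. Each resulting class has the following properties:
\begin{itemize}
\item it has $O(1/\omega)$ members, each of weight $O(\omega)$;
\item if $n=3$, it is covered by $O(N^{\beta_i})$ strips, and it has weight
$O(N^{-\beta_i})$ in every strip.
\end{itemize}
By pigeonholing, one class again satisfies \eqref{select}, with a new value of $D_i$.
If $D_i$ has dropped by more than $\tau^2$, we start again from this class. That can
happen only $O_\tau(1)$ times. When we stop, the weights have grown by at most
$N^{\tau^2}$ in the last round, so the listed properties persist. We may assume that
$0\le\beta_i\le\tau$, since $O(N^\tau)$ strips always suffice.

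Now choose $P_{i-1}$ uniformly among the members of $\cS$ present at $P_i$. After the
last step put $\xi=c(\theta_0)$. Condition on never having been discarded, and
regularize. If $\tau\to0$ slowly enough, this multiplies probabilities by at most
$N^{\tau^2}$. Gibbs' inequality then gives
\begin{equation}\label{gibbs}
\HH(\theta_{i-1}|P_i,P_{i+1},\dots)\ge D_i,\qquad
\HH(P_{i-1}|B(P_i))\ge\log_N(1/\omega)\quad(i\text{ odd}).
\end{equation}
Every $\theta_i$ lies within $O(1)$ side lengths of $\xi$, and $z\in N^{O(\tau^2)}P_i$.
So for $y=j\tau$, the variables $P_{2j}$ and $\Omega_{y,y}$ determine each other. Put
\[\gamma_i=\alpha_i-\alpha_{i-1}-D_i,\quad\alpha(y)=\alpha_{2j},\quad
\gamma(y)=\sum_{i<2j\text{ odd}}(\gamma_i)_+,\quad\beta(y)=\sum_{i<2j\text{ odd}}\beta_i,\]
with $\beta=0$ if $n>3$. The triangle inequality gives $\gamma_i\le D_i\le d_i\tau$.
We pass to limits at all levels. Then $\gamma$ and $\beta$ are Lipschitz, and (1) follows
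from Lemma~\ref{loc}. Part (3) follows from \eqref{gibbs} and the chain rule, because the
odd steps refine only $\xi_\perp$.

\subsection{Orthogonality}
Apply Bernstein's inequality at time $t_I$ to the sum of the packets present in one small
box. These packets are almost orthogonal. It follows that at most
$N^{d_i\tau-\gamma_i}$ packets in that box satisfy \eqref{select}. Thus
\begin{equation}\label{orth}
\HH(P_i|b(P_i))\le d_i\tau-\gamma_i .
\end{equation}
To prove (2), condition throughout on $(\xi_y,t_{2y})$. For $2y'/\tau\le i\le2y/\tau$,
let $Y_i$ be the box dual to $\theta_i$ that contains $x^{(y)}$. Then $(\theta_i,Y_i)$ is
equivalent to $P_i$, and $(\theta_i,Y_{i-1})$ is equivalent to $b(P_i)$. Put
$G_i=\alpha_i+\HH(\theta_i|Y_i)$. By \eqref{gibbs} and \eqref{orth},
\[G_i-G_{i-1}\le\gamma_i-\II(\theta_i;Y_i|Y_{i-1})
\le\min\{\gamma_i,\ d_i\tau-\HH(Y_i|Y_{i-1})\}.\]
The left sides add up to the left side of (2). Using the second bound for every $i$ gives
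$n\Delta y-h_y^1-h_y^\perp$. Using the first bound for odd $i$ and the second for even $i$
gives $\Delta\gamma+\Delta y-h^1_y$. Indeed,
$\sum_{i\text{ even}}\HH(Y_i|Y_{i-1})\ge h_y^1$, as one sees by conditioning each term on
$[x_\perp^{(y)}]_y$. This proves (2).

\subsection{Decoupling}
Let $L_i=-\alpha_i-\HH(P_i)-\log_N|P_i|$, so that $L_{2j}=L(j\tau)$. By \eqref{gibbs},
\[\HH(b(P_i))+D_i\le\HH(P_{i-1})+\log_N(|I'|/|I|).\]
With \eqref{orth}, this gives $L_i\ge L_{i-1}$.

Let $i$ be odd, and fix a big box. In the frame of $\theta$, freeze $x_1$, insert a time
cutoff with compact Fourier support, and rescale $I'$ to unit length. Then
Theorem~\ref{dec} applies to $u_\cS$, with $d=n-1$, $A=N^\tau$ and $\eps\sim\tau$. Each
packet $P$ satisfying \eqref{select} contributes $|P|N^{(1+2/d)\alpha_i}$ to the integral,
by local constancy. Integrating in $x_1$, we obtain
\[\#\{P\}\,|P|\,N^{(1+2/d)\alpha_i}\le N^{2D_i/d}\,\#\cS\,|P'|\,N^{(1+2/d)\alpha_{i-1}} .\]
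Each of $P_i$ and $P_{i-1}$ determines $B(P_i)$. So \eqref{gibbs} turns this into
$2\gamma_i\le d(L_i-L_{i-1})$. Summing gives (4).

If $n=3$, first split $\cS$ into its $O(N^{\beta_i})$ strips. For each strip, pass to a
frame in which its central line contains the origin. Freeze the variable normal to the strip as well,
and use Theorem~\ref{dec} with $d=1$. H\"older's inequality in $L^6$ costs $N^{5\beta_i}$.
So $2\gamma_i\le L_i-L_{i-1}+5\beta_i$, which gives the first part of (5).

Finally, let $2y'/\tau<i\le2y/\tau$. The box $B(P_i)$ determines $\Omega_{y,y''}$ up to
neighbouring values. Fix a value of $\Omega_{y,y''}$ and its strip $\Pi$. Consider the event
that $B(P_i)$ is adjacent to this value and that $\theta_i$ is within $O(1)$ side lengths of
$\R\times\Pi$. Before the final conditioning, each odd step reduces the probability of this
event by a factor $N^{-\beta_i}$, by the bound on the weight of a strip. The adjacency
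constants change by a bounded factor at each step. Multiplying these bounds and summing over the
values of $\Omega_{y,y''}$ completes the proof of (5). \qed

\end{document}
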